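# Deterministic integer linear algebra in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic algorithms for the determinant, rank and Smith form of an $n\times n$ integer matrix with $b$-bit entries, for a short basis of the lattice it generates, and, if it is nonsingular, for its Hermite form. Each uses $\tilde O(n^\omega b)$ bit operations, the cost of one matrix product. The best previous deterministic bounds had exponent about $3.25$ for the determinant and for lattice bases, and $\omega+1$ for the normal forms. In particular, randomization is not needed to compute an integer determinant in matrix multiplication time.

## 1. Introduction

Fix $2<\omega\le 3$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ ring operations; $\omega=2.372$ is admissible. The notation $\tilde O(f)$ hides a power of $\log f$. Vectors are rows, $L(A)$ is the lattice generated by the rows of $A$, and $\|\cdot\|$ is the Euclidean or spectral norm. Logarithms are binary.

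### Previous results

Klein and Reuter [KR23] generalized the Euclidean algorithm to lattice basis computation, and asked whether it could beat the bit complexity obtained by Storjohann and Labahn in 1996 [SL96]. They later lowered the exponent from $\omega+1$ to $\omega(2)$ [KR25]. Here $3\le\omega(2)<3.251$ is the exponent of an $n\times n$ by $n\times n^2$ product. Reuter [Reu26] obtained the same exponent for the determinant. She states as an open question whether randomization is needed to reach Storjohann's Las Vegas bound $\tilde O(n^\omega b)$ from 2005.

The table gives the best published bounds $\tilde O(n^e b)$ known to us, for dimensions $O(n)$.

| Problem | Deterministic $e$ | Las Vegas $e$ | This paper (deterministic) |
|---|---|---|---|
| Determinant | $\omega(2)$ [Reu26] | $\omega$ [Sto05] | $\omega$ |
| Rank | $\omega+1$; $\omega(2)$ for singularity [Reu26] | $\omega$ [Sto09] | $\omega$ |
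| Hermite form, full column rank | $\omega+1$ [SL96] | $\omega$ [LS26] | $\omega$ |
| Smith form | $\omega+1$ [Sto96] | $\omega$, nonsingular input [BLS20] | $\omega$ |
| Short lattice basis | $\omega(2)$ [KR25] | none better | $\omega$ |

Deterministic exponent $\omega$ was known for nonsingular linear systems [BLS19], for testing unimodularity [PS12], and for lattice bases with $O(1)$ surplus generators [LS22]. It is also known, counting field or ring operations rather than bit operations, for determinants and Hermite forms of polynomial matrices [LNZ17] and for division-free determinants [Vil26].

### The result

**Theorem 1.** Let $A\in\mathbb Z^{m\times n}$ have entries of at most $b$ bits, and let $\mu=\min(m,n)$. Each of the following can be computed deterministically in $\tilde O(mn\mu^{\omega-2}b)$ bit operations.

- **(a)** The rank $\rho$ of $A$, and its row and column rank profiles (the lexicographically first maximal independent sets).
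- **(b)** The determinant, if $m=n$.
- **(c)** The Hermite form, if $\rho=n$.
- **(d)** A basis $v_1,\dots,v_\rho$ of $L(A)$ with $\|v_i\|\le\max(1,\sqrt i/2)\,R$, where $R$ is the largest length of a row of $A$.
- **(e)** An integer solution of $xA=c$, or the answer that none exists, for a given $c\in\mathbb Z^n$ with $b$-bit entries.
- **(f)** The Smith form.

The length bound in (d) is the classical one from Gram–Schmidt size reduction [MG02]. The rank hypothesis in (c) is needed: for unimodular $U$, the Hermite form of $(U\ \ I)$ contains $U^{-1}$, which can have $\Omega(n^3b)$ bits. We do not compute unimodular multipliers. The hidden constants are large, and we make no claim of practicality.

### The method

We eliminate in $k$ blocks, where $k$ is a large constant. Each pivot block is a rational Schur complement of order about $n/k$, whose entries may have $nb$ bits. We replace it by an *integer* matrix of at most about twice that order, with $O(kb)$-bit entries, that carries the lattice information we need. The $k$ recursive calls then have total weight
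$$k\cdot O(n/k)^\omega\cdot O(kb)=O(k^{2-\omega})\,n^\omega b,$$
so the recursion converges geometrically.

This needs three ingredients:

- sums and relation lattices for triangular bases, obtained from a sorting network (Section 3);
- a way to confine ill-conditioning to the last block (Section 4);
- the compression itself (Section 5).

Throughout, $k$ is a fixed positive integer with
$$26\cdot 6^\omega\,k^{2-\omega}\le \tfrac12. \tag{1}$$
We use the following principle repeatedly. Suppose a call of weight $w$ costs $\tilde O(w)$ apart from its recursive calls, and these have total weight at most $w/2$. Then the total cost is $\tilde O(w)$. We also use quasi-linear integer multiplication, division and extended gcd without comment.

## 2. Arithmetic with unbalanced matrices

Fix integers $n$ and $\beta\ge\log^2(2n)$. In this section all matrices have $O(n)$ rows and columns. Implied constants in conclusions depend only on those in hypotheses.

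- A computation is **fast** if it is deterministic and takes $\tilde O(n^\omega\beta)$ bit operations.
- A real matrix is **small** if its norm is at most $2^{O(\beta)}$.
- A **scale** is a diagonal matrix $\Delta$ of positive integers with $\log\det\Delta=O(n\beta)$. An integer matrix $Y$ **fits** $\Delta$ if $Y\Delta^{-1}$ is small.
- $Y$ is **column-compact** if it fits some scale. Equivalently, the maximal bit lengths of its columns sum to $O(n\beta)$. It is **row-compact** if $Y^T$ is column-compact.
- A nonsingular integer matrix $W$ is **tame** if it comes with a scale $\Delta$ such that $W\Delta^{-1}$ and its inverse are small.
- An $s\times s$ upper triangular integer matrix $T$ with positive diagonal part $\Delta_T$ is **reduced** if
$$\|T\Delta_T^{-1}\|,\ \|\Delta_TT^{-1}\|\le 2^{\lambda(s)},\qquad \lambda(s)=\lceil\log s\rceil^2.$$

A reduced $T$ with $\log\det T=O(n\beta)$ is tame with scale $\Delta_T$. We use three standard facts.

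**(F1) Products.** The product of a small integer matrix and a column-compact matrix is fast. Cut the columns of the second factor into $\beta$-bit digits, which gives $O(n)$ columns in all. This is partial linearization, as in [LS26].

**(F2) Approximate inverses.** If $\Omega$ and $\Omega^{-1}$ are small, then $\Omega^{-1}$ can be approximated fast, to any prescribed accuracy $2^{-O(\beta)}$, from an $O(\beta)$-bit approximation of $\Omega$.

To do so, invert $\Omega^T\Omega$ by recursive $2\times2$ block inversion. Every matrix inverted in the exact recursion has its eigenvalues between the extreme eigenvalues of $\Omega^T\Omega$. Each level therefore multiplies the error bound by $2^{O(\beta)}$, and working precision $O(\beta\log 2n)$ suffices; see [DDH07].

**(F3) Online products.** Let $\Gamma$ be square and column-compact. Suppose a small integer matrix $Q$ is generated column by column, and column $j$ is determined once $\sum_{l<j}Q_{*l}\Gamma_{lj}$ is known. Then all these sums can be supplied fast.

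Generate the first half of the columns recursively, add their contribution to the second half by one product, and recurse on the second half. On the level with blocks of width $u$, each column of $\Gamma$ occurs in at most one product. After cutting into digits, that level consists of $O((n/u)^2)$ products of small $u\times u$ matrices.

The first lemma is Seysen's size reduction [Sey93].

**Lemma 2.** Let $T$ be upper triangular with positive diagonal, and tame with scale $\Delta_T$. A reduced basis of $L(T)$ can be computed fast.

*Proof.* Let $\Omega=T\Delta_T^{-1}$, of order $s$. We construct a unit upper triangular integer matrix $U$ with $\|(U\Omega)^{\pm1}\|\le2^{\lambda(s)}$. For $s=1$ take $U=1$.

Otherwise split $\Omega=\begin{pmatrix}\Omega_1&\Theta\\0&\Omega_2\end{pmatrix}$ evenly, and find $U_1,U_2$ recursively. By (F2) and rounding, find an integer matrix $Q$ such that all entries of $E=U_1\Theta(U_2\Omega_2)^{-1}-Q$ have absolute value less than 1. Set
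$$U=\begin{pmatrix}U_1&-QU_2\\0&U_2\end{pmatrix},\qquad\text{so that}\qquad U\Omega=\begin{pmatrix}I&E\\0&I\end{pmatrix}\begin{pmatrix}U_1\Omega_1&0\\0&U_2\Omega_2\end{pmatrix}.$$
The first factor and its inverse have norm at most $1+s/2\le s$. Since $\lambda(\lceil s/2\rceil)+\log s\le\lambda(s)$, the bound follows.

Every $U$ in the recursion is a matrix of norm at most $2^{\lambda(s)}$ times a diagonal block of $\Omega^{-1}$. So all of them are uniformly small, and a node of order $u$ costs $\tilde O(u^\omega\beta)$. Finally compute $UT$ by (F1). ∎

If $\begin{pmatrix}T_1&*\\0&T_2\end{pmatrix}$ is a basis of $\Lambda$, then $T_1$ is a basis of the projection of $\Lambda$ to the first coordinates, and $T_2$ is a basis of $\{z:(0,z)\in\Lambda\}$. Diagonal blocks of a reduced matrix with log-determinant $O(n\beta)$ satisfy the hypothesis of Lemma 2. We tacitly reduce them when we extract them.

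Call $Y'$ a **remainder** of $Y$ modulo $W$ if the rows of $Y-Y'$ lie in $L(W)$ and all entries of $Y'W^{-1}$ have absolute value less than 1. This is the parallelepiped remainder of [KR23], with slack in the rounding. The next lemma is a real analogue of high-order lifting [Sto05].

**Lemma 3.** Let $W$ be tame. A remainder of an integer matrix $Y$ modulo $W$ can be computed fast in each of these cases:

1. the rows of $Y$ are given as $2^{t_i}y_i$, with $y_i$ a small integer vector and $0\le t_i=O(n\beta)$;
2. $Y$ is row-compact or column-compact.

*Proof.* Let $\Delta$ be the scale of $W$. Every remainder fits $\Delta$, with a uniform constant.

Suppose first that $Y$ fits $\Delta$. Then $YW^{-1}=(Y\Delta^{-1})(W\Delta^{-1})^{-1}$ is small. Approximate it by (F2), round to an integer matrix $Q$, and compute $Y-QW$ by (F1). Call this a *short division*.

Let $Z$ have the rows $2^{t\beta}e_j$, for all $j$ and all $t\ge0$ with $2^{t\beta}\le\Delta_{jj}$. It has $O(n)$ rows and fits $\Delta$. Cutting into digits writes any $Y$ that fits $\Delta$ as $\bar YZ$, with $\bar Y$ small and integral. If $R$ is a remainder of $aZ$ for an integer $a$, then $\bar YR\equiv aY$ modulo $L(W)$, and $\bar YR$ fits $\Delta$. So $R$ lets us multiply by $a$ modulo $L(W)$, using one product and one short division.

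Start from a remainder of $2Z$ and apply this with $Y=R$ repeatedly. This gives remainders of $2^{2^\ell}Z$ for all $\ell\le\log(n\beta)+O(1)$. For case 1, go through these $\ell$, and multiply by $2^{2^\ell}$ the rows $i$ for which bit $\ell$ of $t_i$ is set.

In case 2, cutting into digits gives $Y=QY_0$, where $Q$ is small and integral, and $Y_0$ has $O(n)$ rows of the form in case 1. For row-compact $Y$ these are its shifted digit rows. For column-compact $Y$ they are vectors $2^{t\beta}e_j$. Replace $Y_0$ by a remainder, multiply by $Q$, and finish with a short division. ∎

**Lemma 4 (gluing).** Let $W=\begin{pmatrix}W_1&B\\0&W_2\end{pmatrix}$ be a nonsingular integer matrix, with $W_1$ tame, $B$ column-compact and $\log|\det W_2|=O(n\beta)$. Given reduced bases $T_1,T_2$ of $L(W_1),L(W_2)$, a reduced basis of $L(W)$ can be computed fast.

*Proof.* Compute a remainder $ET_2$ of $B$ modulo $T_2$. Then
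$$W'=\begin{pmatrix}W_1&ET_2\\0&T_2\end{pmatrix}=\begin{pmatrix}I&E\\0&I\end{pmatrix}\begin{pmatrix}W_1&0\\0&T_2\end{pmatrix}$$
is a tame basis of $L(W)$.

Compute a remainder $(F_1\ \ F_2)W'$ of the column-compact matrix $(T_1\ \ 0)$ modulo $W'$. The matrix $F_1$ differs from $T_1W_1^{-1}$ by an integer matrix, so it is integral. Its entries are less than 1 in absolute value, so $F_1=0$. Hence the rows of
$$\begin{pmatrix}T_1&-F_2T_2\\0&T_2\end{pmatrix}$$
lie in $L(W)$. Comparing determinants shows that they form a basis. It factors as $W'$ does, so it is tame with its diagonal as scale. Apply Lemma 2. ∎

## 3. Reordering coordinates by a sorting network

**Proposition 5.** Let $T$ be reduced of order $n$, let $d=\log\det T$, and let $\Pi$ be a permutation matrix. A reduced basis of $L(T\Pi)$ can be computed deterministically in $\tilde O(n^{\omega-1}(d+n))$ bit operations.

*Proof.* Give the call weight $w=n^{\omega-1}(d+n)$, and put $\beta=\lceil d/n+\log^2(2n)\rceil$. Fast operations then cost $\tilde O(w)$. If $n\le k$, compute the Hermite form with $O(1)$ extended gcds and apply Lemma 2.

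Otherwise pad $T$ with an identity block to order $kr$, where $r=\lceil n/k\rceil\le2n/k$. The new coordinates are last in the target order and are projected away at the end. Divide the coordinates into $k$ groups of $r$ consecutive ones.

Block odd–even transposition sort [BS78] reaches any target order in $k$ rounds. Each round sorts the coordinates within disjoint pairs of adjacent groups. We maintain a reduced basis for the current order.

In one round, permuting the columns of the current basis gives a column-compact block upper triangular matrix. Each diagonal block is a column permutation of a diagonal block of the current basis, so it is tame. For each permuted block, find a reduced basis of its lattice by a recursive call of order $2r$. Then apply Lemma 4 at most $k$ times, from the bottom up.

The log-determinants of the diagonal blocks are nonnegative and sum to $d$ in every round. So the recursive calls of all $k$ rounds have total weight at most
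$$k\,(4n/k)^{\omega-1}(d+2n)\le 2\cdot4^{\omega-1}k^{2-\omega}\,w\le w/2,$$
by (1). ∎

**Corollary 6 (sums and relations).** In the setting of Section 2, let $T$ be reduced with $\log\det T=O(n\beta)$, and let $F$ be row-compact or column-compact. A reduced basis $\begin{pmatrix}G&*\\0&D\end{pmatrix}$ of
$$\Lambda=\{(z,y)\text{ integral}: z-yF\in L(T)\}$$
can be computed fast. Its diagonal blocks satisfy
$$L(G)=L(T)+L(F),\qquad L(D)=\{y:yF\in L(T)\},\qquad \det G\,\det D=\det T.$$

*Proof.* Replace $F$ by a remainder modulo $T$, which does not change $\Lambda$. Apply Lemma 4 to $\begin{pmatrix}I&F\\0&T\end{pmatrix}$. Then swap the two groups of coordinates by Proposition 5. The identities follow from the description of diagonal blocks after Lemma 2. ∎

## 4. Confining ill-conditioning to few coordinates

The inverse of an integer matrix with $\beta$-bit entries can have norm $2^{\Omega(n\beta)}$, which is too large for (F2). We show that for positive definite matrices, deleting $n/k$ coordinates removes the problem. The determinant potential in the proof is related to online ridge leverage scores [CMP16].

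From now on, constants hidden in "small" and "fast" may depend on $k$. The bounds that drive the recursion are given explicitly.

**Lemma 7.** Let $M$ be a symmetric positive definite integer matrix of order $s\le n$, with $\|M\|\le2^\beta$ and $\beta\ge\log^2(2n)$. One can compute fast an index set $J$ with $|J|\le n/k$ such that every principal submatrix $P$ avoiding $J$ satisfies $\|P^{-1}\|\le2^{6k\beta}$.

*Proof.* Put $\theta=2^{2k\beta}$, $\varepsilon=2^{-\beta-3}/\theta$ and $M_0=M+\varepsilon I$. For $j=1,\dots,s$, let $u_j=(M_{j-1}^{-1})_{jj}$, and compute some $\tilde u_j\in[u_j/2,2u_j]$. If $\tilde u_j\ge2\theta$, put $j$ into $J$ and set $M_j=M_{j-1}+e_j^Te_j$. Otherwise set $M_j=M_{j-1}$.

*Size of $J$.* Each selected index multiplies the determinant by $1+u_j>\theta$. We have $\det M_0\ge\det M\ge1$ and $\det M_s\le(2^\beta+2)^s\le2^{2\beta n}$. Hence $|J|\le n/k$.

*Conditioning.* For $j\notin J$ we have $(M_s^{-1})_{jj}\le u_j\le4\theta$. If $P=M_{QQ}$ with $Q\cap J=\emptyset$, then
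$$(P+\varepsilon I)^{-1}=((M_s)_{QQ})^{-1}\preceq(M_s^{-1})_{QQ}.$$
The right side has trace at most $4n\theta\le1/(2\varepsilon)$. So $P\succeq\varepsilon I$, and $1/\varepsilon\le2^{6k\beta}$.

*Computing the $\tilde u_j$.* For positive definite $\Sigma$, write $\operatorname{Sc}_Q(\Sigma)=((\Sigma^{-1})_{QQ})^{-1}$ for its Schur complement onto $Q$. For an interval $Q$ starting at $j$, let $\Sigma_Q=\operatorname{Sc}_Q(M_{j-1})$. Then $\Sigma_{[1,s]}=M_0$ and $\Sigma_{\{j\}}=1/u_j$. If $Q$ has left and right halves $Q_1,Q_2$, then
$$\Sigma_{Q_1}=\operatorname{Sc}_{Q_1}(\Sigma_Q),\qquad \Sigma_{Q_2}=\operatorname{Sc}_{Q_2}\Big(\Sigma_Q+\sum_{j\in J\cap Q_1}e_j^Te_j\Big).$$
Use these formulas recursively, finishing $Q_1$ before starting $Q_2$.

All eigenvalues of every $\Sigma_Q$ lie in $[\varepsilon,2^\beta+2]$. Schur complementation is monotone and homogeneous. So both formulas preserve a relative error bound $e^{-\delta}\Sigma\preceq\tilde\Sigma\preceq e^{\delta}\Sigma$. By (F2), each can be evaluated in time $\tilde O(|Q|^\omega\beta)$, with symmetric output, while adding at most $1/(2n)$ to $\delta$. The depth is at most $n$, so $e^\delta<2$ throughout. Summing over the intervals gives $\tilde O(n^\omega\beta)$. ∎

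## 5. Compressing a Schur complement

This is the key step. Clearing the denominators of a Schur complement can give an integer matrix whose entries all have about $n\beta$ bits. We first adjoin a few auxiliary rows, chosen so that a matrix with small entries clears the denominators.

**Lemma 8.** Let $M=\begin{pmatrix}P&B\\C&E\end{pmatrix}$ be a square integer matrix of order at most $n$, with $E$ of order $s$. Assume $\beta\ge\log^2(2n)$, $\|M\|\le2^\beta$, and that $P$ is nonsingular with $\|P^{-1}\|\le2^{6k\beta}$. Let $S=E-CP^{-1}B$.

Given a reduced basis of $L(P)$, one can compute fast an integer matrix $N$ of order $s'+s$, with
$$s'\le n/k,\qquad \|N\|\le2^{13k\beta},$$
such that:

1. for $z\in\mathbb Z^s$, we have $(0,z)\in L(N)$ if and only if $(0,z)\in L(M)$;
2. $N=\bar D\begin{pmatrix}I&*\\0&S\end{pmatrix}$ for a nonsingular matrix $\bar D$.

*Proof.* If $P$ is empty, take $N=E$. Otherwise use Corollary 6 to compute a reduced basis $D$ of $\{y\in\mathbb Z^s:yC\in L(P)\}$. We have $\det D\le|\det P|\le2^{n\beta}$. Since $(x,y)M=(xP+yC,\ xB+yE)$,
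$$\{z:(0,z)\in L(M)\}=\{yS:y\in L(D)\}. \tag{2}$$

*Auxiliary coordinates.* Put $X=2^{k\beta}$, $t_j=\lfloor\log_X D_{jj}\rfloor$ and $s'=\sum_jt_j$. Then $s'\le n/k$. Let $V$ be the $s'\times s$ matrix with rows $X^te_j$, for $1\le t\le t_j$. Define the surjection
$$\pi:\mathbb Z^{s'}\oplus\mathbb Z^s\to\mathbb Z^s,\qquad \pi(y',y)=y'V+y.$$
Name the unit vectors of its domain $e_{j,t}$, for $0\le t\le t_j$, so that $\pi(e_{j,t})=X^te_j$.

*A small basis of $\pi^{-1}(L(D))$.* The $s'$ vectors $Xe_{j,t}-e_{j,t+1}$, for $0\le t<t_j$, form a basis of $\ker\pi$. Since $D$ is reduced,
$$|D_{ij}|\le2^\beta D_{jj}<2^\beta X^{t_j+1}.$$
Expansion in base $X$ therefore lifts each row of $D$ to a vector with entries at most $2^\beta X$ in absolute value. These $s$ lifts and the $s'$ kernel vectors form a basis $\bar D$ of $\pi^{-1}(L(D))$. Its order is at most $2n\le2^\beta$, so $\|\bar D\|\le2^{2\beta}X$.

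*The matrix $N$.* The matrix $P$ is tame with scale $I$. The rows of $VC$ are rows of $C$ multiplied by powers $X^t\le2^{n\beta}$. By case 1 of Lemma 3, compute a remainder $C'$ of $VC$ modulo $P$. Set
$$S^+=\begin{pmatrix}I&-C'P^{-1}B\\0&S\end{pmatrix},\qquad N=\bar DS^+.$$
Property 2 holds by definition.

For $(y',y)\in L(\bar D)$ we have $y'C'+yC\equiv\pi(y',y)\,C\equiv0$ modulo $L(P)$. Hence
$$(y',y)S^+=\big(y',\ yE-(y'C'+yC)P^{-1}B\big)$$
is integral, and so is $N$. The vectors of $L(N)$ whose first part vanishes are those with $y'=0$. They are exactly the vectors $(0,yS)$ with $y\in L(D)$. With (2), this proves property 1.

Finally, $\|C'P^{-1}\|\le n$, so
$$\|S^+\|\le1+n2^\beta+2^\beta+2^{2\beta+6k\beta}\le2^{4\beta+6k\beta}.$$
Thus $\|N\|\le2^{6\beta+7k\beta}\le2^{13k\beta}$. All factors in the formula for $N$ are small. We obtain $N$ exactly by approximating $P^{-1}$ with (F2), evaluating the formula, and rounding. ∎

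## 6. The two main recursions

**Theorem 9.** Let $A\in\mathbb Z^{n\times n}$ be nonsingular, with $\|A\|\le2^\beta$ and $\beta\ge\log^2(2n)$. A reduced basis of $L(A)$ can be computed deterministically in $\tilde O(n^\omega\beta)$ bit operations.

*Proof.* Give the call weight $n^\omega\beta$. If $n\le k$, compute the Hermite form with $O(1)$ extended gcds and apply Lemma 2.

Otherwise let $r=\lceil n/k\rceil\le2n/k$ and $M=A^TA$. Then $M$ is positive definite, $\|M\|\le2^{2\beta}$, and $L(M)\subseteq L(A)$. We use Lemmas 7 and 8 with $2\beta$ in place of $\beta$.

Find $J$ by Lemma 7, and permute the rows and columns of $M$ so that $J$ comes last. Cut the indices into at most $k$ intervals of length at most $r$, with the last containing $J$. Let $M_i$ be the principal submatrix on the first $i$ intervals. We compute reduced bases of $L(M_1),L(M_2),\dots$ in turn.

Write $M_i=\begin{pmatrix}P&B\\C&E\end{pmatrix}$ with $P=M_{i-1}$. Since $P$ avoids $J$, it satisfies the hypothesis of Lemma 8 and is tame.

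1. Compute $N$ by Lemma 8. It has order at most $2r$ and norm at most $2^{26k\beta}$. It is nonsingular because $S$ is positive definite.
2. Recursively compute a reduced basis of $L(N)$. By property 1 of Lemma 8, its trailing block $K$ is a basis of $\{z:(0,z)\in L(M_i)\}$. In particular $\det K\le\det M_i$.
3. Use the identity
$$L(M_i)=L\begin{pmatrix}P&B\\0&K\end{pmatrix}+L\big((C\ \ E)\big).$$
Lemma 4 gives a reduced basis of the first summand, and Corollary 6 gives one of the sum.

At the end, undo the permutation by Proposition 5. Then apply Corollary 6 to $L(A)=L(M)+L(A)$.

Apart from the recursive calls, we performed a constant number of fast operations. The recursive calls have total weight at most
$$k\,(4n/k)^\omega\cdot26k\beta\le\tfrac12n^\omega\beta,$$
by (1). ∎

**Theorem 10.** Let $A\in\mathbb Z^{n\times n}$ be arbitrary, with $\|A\|\le2^\beta$ and $\beta\ge\log^2(2n)$. Its column rank profile can be computed deterministically in $\tilde O(n^\omega\beta)$ bit operations.

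*Proof.* For $n\le k$, use Gaussian elimination. Otherwise let $M=A^TA$, and process the columns in at most $k$ consecutive intervals $Q$ of length at most $r=\lceil n/k\rceil$. Let $H$ be the rank profile of the columns before $Q$.

The matrix $M_{HH}$ is positive definite. Lemma 7 gives $J\subseteq H$. Let $P$ be the principal submatrix on $H\setminus J$, and compute a reduced basis of $L(P)$ by Theorem 9. Apply Lemma 8 to the principal submatrix of $M$ indexed by $H\setminus J,\ J,\ Q$, in this order. The resulting $N$ has order at most $3r$ and norm at most $2^{26k\beta}$.

Project the columns of $A$ in $J\cup Q$ orthogonally to the columns in $H\setminus J$. The Schur complement $S$ is the Gram matrix of these projections, so its columns satisfy the same linear relations as they do. By property 2 of Lemma 8, a column in $Q$ belongs to the rank profile of $A$ exactly when the corresponding column belongs to that of $N$. Compute the latter recursively.

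The recursive calls have total weight at most $k(6n/k)^\omega\cdot26k\beta\le\frac12n^\omega\beta$. ∎

## 7. Proof of Theorem 1(a)–(e)

Take $\beta=b+\lceil\log^2(2mn)\rceil$.

**(a) Rank profiles.** By transposing, assume $m\ge n$. The column profile of $A$ is that of $A^TA$. For the row profile, process $n$ rows at a time, placed after the at most $n$ independent rows kept so far. This takes $O(m/n)$ applications of Theorem 10, to transposed matrices padded with zeros.

**A reduced basis when $\rho=n$.** Let $A_0$ consist of $n$ independent rows. Split the other rows into blocks $A_1,\dots,A_h$ of at most $n$ rows, with $h=O(m/n)$. Theorem 9 gives a reduced basis $T_0$ of $L(A_0)$. Corollary 6 then gives reduced bases $T_i$ of $L(T_{i-1})+L(A_i)$. The determinants never increase, so every step is fast with the same constants. We obtain a reduced basis $T=T_h$ of $L(A)$ in time $\tilde O(mn^{\omega-1}\beta)$.

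**(b) Determinant.** If $\rho<n$, return 0. Otherwise $|\det A|=\prod_jT_{jj}$. By Chebyshev's bound, some odd prime $p=O(n\beta)$ does not divide this number, and a remainder tree finds one. Computing $\det A$ modulo $p$, in $O(n^\omega)$ field operations, determines the sign.

**(c) Hermite form.** The Hermite basis is $H=QT$, with $Q$ unit upper triangular and integral. The entries of $H\Delta_T^{-1}$ lie in $[0,1]$, so $Q=(H\Delta_T^{-1})(\Delta_TT^{-1})$ is small. For $i<j$,
$$Q_{ij}=-\Big\lfloor\frac{1}{T_{jj}}\sum_{l<j}Q_{il}T_{lj}\Big\rfloor .$$
So (F3) yields $Q$, and (F1) yields $H$.

**(d) Short basis.** As in [KR25], we find a basis with triangular coefficients with respect to independent input vectors, and then shorten it by balancing.

Let $A_0$ have $\rho$ independent rows $a_1,\dots,a_\rho$ of $A$. Let primes denote restriction to the columns in the rank profile. This restriction is injective on the row space of $A$.

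Compute a reduced basis $T$ of $L(A')$. The matrix $V=A_0'T^{-1}$ is small and integral, so (F2) and rounding give it. The rows of $V^{-1}A_0$ restrict to $T$, hence form a basis of $L(A)$.

Compute a reduced basis $K$ of $L(V^T)$ by Theorem 9, and put $Y=K^{-T}$. Then $Y$ is a unimodular matrix times $V^{-1}$, so $YA_0$ is a basis of $L(A)$. Also $Y$ is small and lower triangular, with $Y_{ii}=1/K_{ii}$.

Compute a lower triangular dyadic approximation $\tilde Y$ with entrywise error at most $\eta$, rounding the diagonal down. Define a lower triangular $\Xi$ as follows. Put $\Xi_{ii}=\tilde Y_{ii}$. For $j=i-1,\dots,1$, let $f$ be the fractional part of $\tilde Y_{ij}$, and let $w=\sum_{j<l\le i}\Xi_{il}a_l$. Choose $\Xi_{ij}\in\{f,f-1\}$ to minimize $\|w+\Xi_{ij}a_j\|$. Since
$$(1-f)\|w+fa_j\|^2+f\|w+(f-1)a_j\|^2=\|w\|^2+f(1-f)\|a_j\|^2,$$
each step adds at most $R^2/4$ to the squared length. The choice depends on $w$ only through $\langle w,a_j\rangle$. So (F3) computes $\Xi$, using $\Gamma=A_0A_0^T$, the reverse column order, and a common dyadic denominator.

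If $K_{ii}=1$, put $v_i=a_i$. Otherwise let $v_i$ be row $i$ of $(Y-(\tilde Y-\Xi))A_0$. The matrix $\tilde Y-\Xi$ is integral and strictly lower triangular. So all $v_i$ lie in $L(A)$, and their coefficient matrix is triangular with the same diagonal as $Y$. They therefore form a basis.

When $K_{ii}\ge2$, row $i$ of $\Xi A_0$ has squared length at most $iR^2/4$ and lies within $\rho\eta R$ of $v_i$. For a suitable $\eta=2^{-O(\beta)}$, rounding this row gives $v_i$, and $4\|v_i\|^2<iR^2+1$. Both $4\|v_i\|^2$ and $iR^2$ are integers, so $\|v_i\|\le\sqrt i\,R/2$. Beyond (a), the cost is $\tilde O((m+n)\rho^{\omega-1}\beta)$.

**(e) Diophantine systems.** If appending $c$ to $A$ raises the rank, there is no solution. Otherwise we may restrict to the profile columns and assume $\rho=n$. Use the $A_i$ and $T_i$ above.

For $i=h,\dots,1$, Corollary 6 supplies a reduced basis of $\{(z,y):z-yA_i\in L(T_{i-1})\}$. Compute a remainder of $(c,0)$ modulo this basis. As in Lemma 4, its first part vanishes exactly when $c\in L(T_i)$. If it does not vanish, report that there is no solution. Otherwise write the remainder as $(0,-x_i)$, and replace $c$ by $c-x_iA_i\in L(T_{i-1})$.

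All entries of $x_i$ and $c$ have $O(n\beta)$ bits. So these single rows are row-compact, and each step is fast.

Finally solve $x_0A_0=c$ over $\mathbb Q$. The system is solvable exactly when $x_0$ is integral, and then $(x_0,\dots,x_h)$ is a solution. By [BLS19], a nonsingular system with $\beta$-bit entries and an $O(n\beta)$-bit right side can be solved deterministically in $\tilde O(n^\omega\beta)$ bit operations. ∎

## 8. Proof of Theorem 1(f): the Smith form

We use one more published result [Sto00, Chapter 7]. The Smith form of an $n\times n$ matrix over $\mathbb Z/N$, with invertible transformation matrices, can be computed deterministically in $\tilde O(n^\omega\log N)$ bit operations. Applied to an invertible matrix, this also gives its inverse.

The basis from (d) has the same nonzero invariant factors as $A$, and its transpose has full column rank. By Section 7, it therefore suffices to prove the following.

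**Proposition 11.** The Smith form of a reduced matrix $T$ of order $n$, with $d=\log\det T$, can be computed deterministically in $\tilde O(n^{\omega-1}(d+n))$ bit operations.

*Proof.* For $n<24$, take gcds of minors. Otherwise put $q=\lceil n/8\rceil$, so that $3q\le n/2$, and put $\beta=\lceil d/n+\log^2(2n)\rceil$. Let $G=\mathbb Z^n/L(T)$. We find an $O(\beta)$-bit integer $\sigma$ and $3q$ generators of $\sigma G$, and then recurse on $\sigma G$.

List invariant factors in decreasing order. Let $s_1,\dots,s_n$ be those of $T$. Let $h_j=T_{jj}$, and let $t_1,\dots,t_n$ be the invariant factors of $\operatorname{diag}(h_1,\dots,h_n)$.

*Step 1: the diagonal.* Let $t_i^{(j)}$ be the $i$th invariant factor of $\operatorname{diag}(h_1,\dots,h_j)$. Use the conventions $t_i^{(j)}=1$ for $i>j$ and $t_0^{(j)}=0$. Inserting one valuation into a sorted list shows that
$$t_i^{(j)}=\operatorname{lcm}\big(t_i^{(j-1)},\ \gcd(t_{i-1}^{(j-1)},h_j)\big).$$
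Let $u_{ij}$ be the largest divisor of $t_i^{(j)}$ coprime to $t_i^{(j-1)}$. Let $c_{ij}$ be the largest divisor of $t_i$ coprime to $u_{ij}$, and put $c_i=(c_{i1},\dots,c_{in})$.

The largest divisor of $a$ coprime to $a'$ is $a/\gcd(a,(a')^{\lceil\log a\rceil})$, which modular powering finds in quasi-linear time. We have $t_i^{(j)}\mid t_i$ and $\sum\log t_i=\sum\log h_j=d$. So all these numbers are found in time $\tilde O(n(d+n))$.

A prime $p$ divides $u_{ij}$ exactly when $h_j$ is the $i$th diagonal entry divisible by $p$. In that case $p\mid t_i$, and modulo $p$ the vector $c_i$ is a nonzero multiple of $e_j$.

*Step 2: the multiplier.* Put $\sigma=t_{q+1}^7$. Since $t_{q+1}^{q+1}$ divides $\det T$, we have $\log\sigma=O(d/n)$.

The product $s_{q+1}\cdots s_n$ is the gcd of the minors of $T$ of order $n-q$. It divides the gcd of the principal ones, which is $t_{q+1}\cdots t_n$. As $n-q\le7q$,
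$$s_{2q}^{\,q}\ \mid\ s_{q+1}\cdots s_n\ \mid\ t_{q+1}\cdots t_n\ \mid\ \sigma^q.$$
Hence $s_{2q}\mid\sigma$.

Compute a Smith decomposition $UTV$ modulo $\sigma^2$. Suitably ordered, the rows $g_i$ of $V^{-1}$ give $G/\sigma^2G=\bigoplus_i\langle g_i\rangle$, where $g_i$ has order $\gcd(s_i,\sigma^2)$. In particular we learn every $\gcd(s_i,\sigma)$. If $\sigma=1$, skip this computation and take $g_i=0$.

*Step 3: generators.* We claim that
$$\sigma g_1,\dots,\sigma g_{2q},\ \sigma c_1,\dots,\sigma c_q \tag{3}$$
generate $G'=\sigma G$. Since $G'$ is a finite abelian group, it suffices to show that they generate $G'/pG'$ for each prime $p$.

Suppose $p\mid\sigma$. For $i>2q$ we have $s_i\mid\sigma$, so $\sigma g_i=0$ in $G/\sigma^2G$. Thus $\sigma g_1,\dots,\sigma g_{2q}$ generate $\sigma G/\sigma^2G$, and hence its quotient $G'/pG'$.

Suppose $p\nmid\sigma$. Then at most $q$ of the $h_j$ are divisible by $p$. When $p\nmid h_j$, row $j$ of $T$ expresses $e_j$ in $G/pG$ through later unit vectors. So the $e_j$ with $p\mid h_j$ generate $G/pG$. By Step 1, so do $c_1,\dots,c_q$. Multiplying by $\sigma$ gives generators of $G'/pG'$. This proves the claim.

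*Step 4: recursion.* The matrix $F$ with rows (3) is row-compact, because $c_{ij}\le t_i$ and $\log\sigma=O(\beta)$. Corollary 6 gives a reduced basis $D$ of $\{y:yF\in L(T)\}$. Then $\mathbb Z^{3q}/L(D)\cong G'$ and $\det D\le\det T$.

Recursively compute the invariant factors $s_i'$ of $D$, and pad the list with ones. The invariant factors of $\sigma G$ are $s_i/\gcd(s_i,\sigma)$, so
$$s_i=\gcd(s_i,\sigma)\,s_i'.$$
All other steps are fast. The single recursive call has order at most $n/2$, and hence at most half the weight $n^{\omega-1}(d+n)$. ∎

This completes the proof of Theorem 1.
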